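\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\G}{\mathbf{\Gamma}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\CT}{\mathrm{CT}}
\newtheorem{thm}{Theorem}[section]
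\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\begin{document}

\title{Finite dimensional representations of wreath product symplectic reflection algebras and canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}

In this paper we determine all the finite dimensional irreducible representations of the symplectic reflection algebra $H_{1,k,c}(\G_N)$ of \cite{EG}, together with their characters. Here $\G_N=S_N\ltimes\Gamma^N$ with $N\geq2$, the group $\Gamma$ is any nontrivial finite subgroup of $SL(2,\C)$, and the parameters $c$ and $k\neq0$ are arbitrary. For $k=0$ the problem reduces to rank one, where it was solved in \cite{CBH}.

Etingof and Montarani \cite{EM}, and then Montarani \cite{M1}, obtained representations by deforming from $k=0$. Their modules are built from rectangular Young diagrams and from rank one modules without mutual extensions. Gan \cite{Ga} proved that no other irreducible module deforms. A formula for the \emph{number} of finite dimensional irreducible representations was conjectured by Etingof \cite{E}. It was proved by Shan and Vasserot \cite{SV} for cyclic $\Gamma$ and by Bezrukavnikov and Losev \cite{BL} in general. For cyclic $\Gamma$ the characters can be extracted from the Kazhdan--Lusztig description of category $\mathcal O$ (see \cite{RSVV}). For the other groups there is no category $\mathcal O$, and as far as we know the characters, and even the dimensions, were known only for special families.

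We attach to $(k,c)$ a Kac--Moody algebra $\fa$. We show that the irreducible representations are indexed by an explicit subset of the canonical basis of $\fa$, and that their characters are constant terms of explicit Laurent series. The representations come from $D$-modules on spaces of quiver representations, through a functor introduced in \cite{CEE} for trivial $\Gamma$ and by Montarani \cite{M2} for quivers. There are three new steps: the functor preserves irreducibility; suitable twisted $D$-modules realize the canonical basis of $\fa$; and the characters of their images are given by vertex operators. The count of \cite{BL} is used at the very end, to see that the list is complete.

\subsection{The algebras $H_{1,k,c}(\G_N)$ and their root systems}

Let $L=\C^2$, with symplectic form $\omega_L$ and symplectic basis $x,y$. For a class function $c$ on $\Gamma\setminus\{1\}$ put $\Lambda=1+\sum_{\gamma\ne1}c_\gamma\gamma$. As in \cite{GG} and \cite{M1}, $H=H_{1,k,c}(\G_N)$ is the quotient of $\G_N\sharp T(L^{\oplus N})$ by the relations
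$$
[x_i,y_i]=\Lambda_i+\frac k2\sum_{j\neq i}\sum_{\gamma\in\Gamma}s_{ij}\gamma_i\gamma_j^{-1},\qquad
[u_i,u'_j]=-\frac k2\sum_{\gamma\in\Gamma}\omega_L(\gamma u,u')s_{ij}\gamma_i\gamma_j^{-1},
$$
where $u,u'\in L$ and $i\ne j$. Multiplying each permutation by its sign gives an isomorphism $H_{1,k,c}\cong H_{1,-k,c}$. So we lose nothing by assuming, throughout the paper, that
$$
k\notin\Q_{\geq0}.
$$
By the character of an $H$-module we mean its character as a $\G_N$-module.

Let $V_i$, $i\in I$, be the irreducible representations of $\Gamma$, with $V_0$ trivial. Let $Q$ be the McKay graph, oriented without oriented cycles. On $\C^I$, with coordinate vectors $\epsilon_i$, we use the standard scalar product ``$\cdot$'' and the forms
$$
\langle\alpha,\beta\rangle=\alpha\cdot\beta-\sum_{a\in Q}\alpha_{t(a)}\beta_{h(a)},\qquad(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle .
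$$
The second form is positive semidefinite on $\mathbf R^I$, and its radical is spanned by $\delta=(\dim V_i)$. The real roots are the $\beta\in\Z^I$ with $(\beta,\beta)=2$. For $\beta\geq0$ we write $Y_\beta=\bigoplus_iV_i^{\oplus\beta_i}$. Put
$$
\lambda_i=\Tr_{V_i}\Lambda,\qquad\nu=k|\Gamma|/2,\qquad\theta=-\lambda/\nu ,
$$
so that $\theta\cdot\delta=-2/k$.

Let $\Psi$ be the set of real roots $\beta$ with $\theta\cdot\beta\in\Z$, and $\Psi^+$ its positive part. Let $\Sigma$ consist of the elements of $\Psi^+$ which are not sums of two or more elements of $\Psi^+$. By Lemma \ref{roots} below, $((\beta,\beta'))_{\beta,\beta'\in\Sigma}$ is a generalized Cartan matrix. We let $\fa$ be the corresponding derived Kac--Moody algebra, with generators $e_\beta,h_\beta,f_\beta$.

The subalgebra $U^-\subset U(\fa)$ generated by the $f_\beta$ is graded by $\deg f_\beta=\beta\in\Z^I$. It has Lusztig's canonical basis $\B=\bigsqcup_\bd\B_\bd$. For a dominant integral weight $\mu$ we write $\sL(\mu)$ for the irreducible $\fa$-module with highest weight $\mu$, and $1_\mu$ for its highest weight vector.

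\subsection{The main result}

For $\bd$ in the lattice $\Z\Sigma\subset\Z^I$ define an integer $n(\bd)$ and an integral weight $\mu_\bd$ of $\fa$ by
$$
n(\bd)=\theta\cdot\bd+\tfrac12(\bd,\bd),\qquad\mu_\bd(h_\beta)=\theta\cdot\beta+(\bd,\beta).
$$
Let $\B(N)$ be the set of those $b\in\B$ whose degree $\bd$ satisfies
$$
n(\bd)=N,\qquad\mu_\bd\ \text{is dominant},\qquad b\,1_{\mu_\bd}\neq0\ \text{in}\ \sL(\mu_\bd).
$$

For a word $\bi=(\beta^1,\dots,\beta^r)$ in the alphabet $\Sigma$ put $f_\bi=f_{\beta^1}\cdots f_{\beta^r}$ and
$$
\varepsilon(\bi)=\prod_{s<t}(-1)^{\langle\beta^s,\beta^t\rangle},\qquad
\Phi_\bi(z)=\prod_tz_t^{-\theta\cdot\beta^t-1}\prod_{s<t}\bigl(z_t^{-1}-z_s^{-1}\bigr)^{(\beta^s,\beta^t)} .
$$
Each factor of the last product is expanded in increasing powers of $z_t/z_s$. Let $z=(z_1,\dots,z_r)$ act on $Y_\bi=Y_{\beta^1}\oplus\dots\oplus Y_{\beta^r}$ by the scalar $z_t$ on the $t$-th summand. Writing $\CT$ for the constant term, we define a class function on $\G_N$ by
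\begin{equation}\label{char}
\Theta_\bi(g)=\varepsilon(\bi)\,\CT\Bigl[\Phi_\bi(z)\,\Tr\bigl(gz\,|\,Y_\bi^{\otimes N}\bigr)\Bigr].
\end{equation}
For $g=1$ the trace is $(\sum_tz_t\dim Y_{\beta^t})^N$.

\begin{thm}\label{mainth}
(i) If $n(\bd)=N$, the rule $f_\bi\mapsto\Theta_\bi$ defines a linear map $\Theta$ from $U^-_\bd$ to the class functions on $\G_N$. For each $b\in\B_\bd$, either $\Theta(b)=0$, or $\Theta(b)$ is, up to sign, the character of a finite dimensional irreducible $H$-module $M_b$. In the second case $\dim M_b=|\Theta(b)(1)|$.

(ii) The functions $\Theta(b)$, $b\in\B(N)$, are linearly independent.

(iii) The map $b\mapsto M_b$ is a bijection from $\B(N)$ onto the set of isomorphism classes of finite dimensional irreducible $H$-modules.
\end{thm}

Thus a finite dimensional $\G_N$-module extends to an $H$-module if and only if its character is a nonnegative integer combination of the characters of the $M_b$, $b\in\B(N)$. The coefficients are the composition multiplicities of any extension. The representations of \cite{EM} and \cite{M1} correspond to the simplest elements of $\B$.

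\begin{coro}\label{rect}
Let $\beta^1,\dots,\beta^r\in\Sigma$ be pairwise orthogonal. Let $W_j$ be the irreducible representation of $S_{N_j}$ whose diagram is a rectangle with $l_j$ rows and $m_j$ columns, where $\sum N_j=N$. If $\theta\cdot\beta^j=m_j-l_j$ for all $j$, then the $\G_N$-module
$$
M=\ind_{\G_{N_1}\times\dots\times\G_{N_r}}^{\G_N}\ \bigotimes_j\bigl(W_j\otimes Y_{\beta^j}^{\otimes N_j}\bigr)
$$
extends to an $H$-module. The extension is irreducible and unique up to isomorphism.
\end{coro}

In \cite[Theorem 1.3]{M1} the $\beta^j$ are the dimension vectors of the rank one modules. The vanishing of $\mathrm{Ext}^1$ assumed there is their orthogonality, and the hyperplanes there are $\theta\cdot\beta^j=m_j-l_j$. The condition $\beta^j\in\Sigma$ holds at a very general point of the intersection of these hyperplanes. Theorem \ref{mainth} decides, at every point with $k\ne0$, whether $M$ extends to an irreducible module.

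\medskip\noindent\textbf{Example.} Suppose that $\Sigma=\{\beta,\beta'\}$, with $(\beta,\beta')=-1$ and $\theta\cdot\beta=\theta\cdot\beta'=0$. Then $Y=Y_\beta$ and $Y'=Y_{\beta'}$ are rank one modules with a nontrivial extension, the case excluded in \cite{M1}. The set $\B(2)$ is empty, and $\B(3)=\{f_{\beta'}f_\beta^{(2)},\,f_\beta f_{\beta'}^{(2)}\}$. By (\ref{char}), the first of the two irreducible representations of $H_{1,k,c}(\G_3)$ is
$$
\ind\bigl((\mathrm{sgn}\otimes Y^{\otimes2})\otimes Y'\bigr)\oplus\ind\bigl(Y\otimes Y'^{\otimes2}\bigr)
$$
as a $\G_3$-module. The second is obtained by exchanging $Y$ and $Y'$.

\medskip
Section \ref{tools} collects what we need from the literature, and Section \ref{proof} contains the proof.

\section{Main tools for the proof of Theorem \ref{mainth}}\label{tools}

\subsection{The root system $\Psi$}

The following facts are standard. We prove them because $\Sigma$ need not be linearly independent.

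\begin{lem}\label{roots}
(i) The set $\Sigma$ is finite, and $(\beta,\beta')\leq0$ for distinct $\beta,\beta'\in\Sigma$.

(ii) Let $\beta\in\Sigma$. If $m\beta$ is a sum of positive roots $\gamma$, real or imaginary, with $\theta\cdot\gamma\in\Z$, then every summand equals $\beta$.

(iii) For $\beta\in\Sigma$ the reflection $s_\beta$ permutes $\Psi^+\setminus\{\beta\}$. The group generated by these reflections moves any element of $\Psi$ into $\Sigma$.
\end{lem}

\begin{proof}
Suppose that $\Psi\neq\emptyset$, $j>0$ and $\theta\cdot j\delta\in\Z$. Then $j\delta$ is a sum of two elements of $\Psi^+$, namely $\gamma$ and $j\delta-\gamma$, where $\gamma$ is the smallest positive root in a coset $\beta+\Z j\delta\subset\Psi$.

If $(\beta,\beta')>0$, then $\beta-\beta'$ is in $\Psi$ or is a multiple of $\delta$. In both cases one of $\beta,\beta'$ decomposes. In particular the elements of $\Sigma$ are distinct modulo $\delta$. This gives (i).

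In (ii) we can refine the sum to $m\beta=m'\beta+\gamma'$, where $\gamma'$ is a sum of elements of $\Sigma\setminus\{\beta\}$. Then $0\leq2(m-m')=(\gamma',\beta)\leq0$, so $\gamma'=0$. Hence each original summand is a multiple of $\beta$, and so equals $\beta$.

If $\gamma\in\Psi^+$ and $s_\beta\gamma<0$, then $(\gamma,\beta)\beta=\gamma+(-s_\beta\gamma)$, so $\gamma=\beta$ by (ii). Finally, any $\gamma\in\Psi^+$ has $(\gamma,\beta)>0$ for some $\beta\in\Sigma$. The last claim follows by induction on the height.
\end{proof}

We also use two facts about an affine quiver without oriented cycles \cite{DR}. The dimension vectors of the indecomposable representations are the positive roots, and a real root $\beta$ belongs to a unique indecomposable $x_\beta$. If moreover $\langle\delta,\beta\rangle\neq0$, then $\End\,x_\beta=\C$.

\subsection{Gan--Ginzburg algebras and $D$-modules}\label{functor}

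Let $\cP$ be the path algebra of the double $\overline Q$, graded by length, and let $\omega=\sum_{a\in Q}[a,a^*]$. Choose primitive idempotents $e_i\in\C\Gamma$ for the $V_i$, and put $e=\sum e_i$. By \cite[\S3]{CBH} there is a graded isomorphism
\begin{equation}\label{cbh}
\cP\cong e(\Gamma\sharp TL)e,\qquad\omega\mapsto\sum_i\delta_ie_i(xy-yx).
\end{equation}
By \cite[Theorem 3.5.2]{GG}, $H$ is Morita equivalent to $A=e^{\otimes N}He^{\otimes N}$. The algebra $A$ is generated by $S_N$ and $N$ copies $\cP^{(\ell)}$ of $\cP$, with the relations
$$
\omega^{(\ell)}=\sum_ie_i^{(\ell)}\Bigl(\lambda_i+\nu\sum_{m\ne\ell}e_i^{(m)}s_{\ell m}\Bigr),\qquad
[a^{*(\ell)},a^{(m)}]=\nu\,e_{t(a)}^{(\ell)}e_{h(a)}^{(m)}s_{\ell m}
$$
for $a\in Q$ and $\ell\neq m$. All other pairs of generators of two different copies commute, and $S_N$ permutes the copies.

Fix a dimension vector $\bd$. Let $U=\bigoplus_i\C^{d_i}$ and $G=G_\bd=\prod_iGL(d_i)$. Let $E=E_\bd$ be the space of representations of $Q$ on $U$, and $D$ the algebra of differential operators on $E$. We regard $\chi\in\C^I$ as the character $\xi\mapsto\sum\chi_i\Tr\,\xi_i$ of $\mathfrak g=\mathrm{Lie}\,G$. A $D$-module is \emph{$\chi$-equivariant} if it has a compatible rational $G$-action in which $\xi\in\mathfrak g$ acts as $\xi_E+\chi(\xi)$. Here $\xi_E$ is the vector field by which $\xi$ acts on $\C[E]$.

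For $a\in Q$ let $X_a\in D\otimes\End\,U$ be the matrix of coordinate functions. Let $X_{a^*}$ be the transposed matrix of the corresponding partial derivatives. We write $\bar X$ for the symbols of these matrices, and $\W:\C[T^*E]\to D$ for Weyl symmetrization. Put
\begin{equation}\label{chi}
\chi_i=-\theta_i-\langle\epsilon_i,\bd\rangle,\qquad\chi'_i=-\theta_i-\tfrac12(\epsilon_i,\bd).
\end{equation}
In coordinates one finds $\xi_E=-\Tr(\xi\,\omega(X))-\sum_{a\in Q}d_{h(a)}\Tr\,\xi_{t(a)}$. Equivalently,
\begin{equation}\label{moment}
\xi_E+\chi(\xi)=-\W\bigl(\Tr\,\xi\,\omega(\bar X)\bigr)+\chi'(\xi).
\end{equation}

\begin{prop}[{\cite[\S3]{M2}}]\label{mont}
Let $S$ be a $\chi$-equivariant $D$-module, with $\chi$ as in (\ref{chi}). Then $F(S)=(S\otimes U^{\otimes N})^G$ is an $A$-module. For $a\in Q$ the elements $a^{(\ell)}$ and $a^{*(\ell)}$ act by $\nu X_a$ and $X_{a^*}$, applied to $S$ and the $\ell$-th copy of $U$. The idempotents and $S_N$ act on $U^{\otimes N}$.
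\end{prop}

The normalization can be checked directly. The second relation of $A$ is the Weyl commutation relation. The first follows from the formula for $\xi_E$, since $\xi_E+\chi(\xi)=-\sum_m\xi^{(m)}$ on invariants. The $H$-module corresponding to $F(S)$ is $(S\otimes Y_\bd^{\otimes N})^G$ as a $\G_N$-module, where $Y_\bd=\bigoplus V_i\otimes\C^{d_i}$. We denote it by $F(S)$ as well.

\subsection{Canonical bases}\label{canon}

The facts below are in \cite[Chapters 1, 14, 33]{Lu}. The free $\Q(v)$-algebra on the $f_\beta$, $\beta\in\Sigma$, has the bilinear form
\begin{equation}\label{form}
\{f_\bi,f_\bj\}=(1-v^{-2})^{-r}\sum_wv^{\,\iota(w)},\qquad\iota(w)=\sum_{s<t,\ w(s)>w(t)}(\beta^s,\beta^t).
\end{equation}
Here $\bi=(\beta^1,\dots,\beta^r)$, and $w$ runs over the permutations which rearrange $\bi$ into $\bj$. Let $\ff$ be the quotient by the radical of this form.

Put $\cA=\Z[v^{\pm1}]$, and let $\ff_\cA$ be the $\cA$-subalgebra generated by the elements $f_\beta^{(m)}=f_\beta^m/[m]!$. These satisfy $\{f_\beta^{(m)},f_\beta^{(m)}\}=\prod_{j=1}^m(1-v^{-2j})^{-1}$. The set $\B$ is a homogeneous $\cA$-basis of $\ff_\cA$. Its elements are fixed by the bar involution, given by $v\mapsto v^{-1}$ and $f_\beta\mapsto f_\beta$, and they satisfy $\{b,b\}\in1+v^{-1}\Z[[v^{-1}]]$. At $v=1$ the algebra $\ff_\cA\otimes\C$ becomes $U^-$. For dominant $\mu$, the vectors $b\,1_\mu$ which are not zero form a basis of $\sL(\mu)$, without repetitions.

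A nonzero integrable highest weight $\fa$-module of highest weight $\mu$ is isomorphic to $\sL(\mu)$. These modules are irreducible and pairwise non-isomorphic \cite[\S\S9.10, 10.4]{K}.

\subsection{Twisted sheaves}\label{twisted}

Let $\chi\in-\theta+\Z^I$. For a dimension vector $\be$ let $\cM_\be$ be the stack $[E_\be/G_\be]$. Let $\cD^\chi(\cM_\be)$ be the bounded derived category of regular holonomic $D$-modules on $\cM_\be$, twisted by the product of the $\chi_i$-th powers of the determinant line bundles. Its heart consists of the regular holonomic $\chi$-equivariant $D$-modules on $E_\be$.

We use the notation of constructible sheaves for these categories. Verdier duality $\mathbb D$ reverses the twist, and $\Hom(K,K'[n])$ is dual to $H_c^{-n}(K\otimes\mathbb DK')$. We call a complex \emph{semisimple} if it is a direct sum of shifts of simple objects of the heart.

Let $\widetilde\cM$ be the stack of representations with a flag of subrepresentations whose successive quotients, starting from the bottom, have dimensions $\be^1,\dots,\be^r$. There are maps
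$$
\cM_{\be^1}\times\dots\times\cM_{\be^r}\xleftarrow{\ p\ }\widetilde\cM\xrightarrow{\ \pi\ }\cM_{\be^1+\dots+\be^r}.
$$
The map $\pi$ is projective. The map $p$ is a vector bundle stack of relative dimension $\dim p=-\sum_{s<t}\langle\be^t,\be^s\rangle$. Determinants are multiplicative, so the two pullbacks of the twist agree. As in \cite[Chapter 9]{Lu} we get an associative product
$$
K_1*\dots*K_r=\pi_!\,p^*(K_1\boxtimes\dots\boxtimes K_r)[\dim p].
$$

The decomposition theorem and the relative hard Lefschetz theorem hold for projective direct images of arbitrary simple regular holonomic $D$-modules, by work of Sabbah and Mochizuki \cite{Sa,Moc}. Deligne's splitting argument, applied with an equivariant ample class, carries the decomposition over to $\cD^\chi$. Hence, if the $K_t$ are simple, then $K_1*\dots*K_r$ is semisimple, and it contains $S[n]$ and $S[-n]$ equally often for each simple $S$.

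\subsection{The number of irreducible representations}

Let $\widehat{\mathfrak g}$ be the affine Lie algebra of $Q$, and $\mathbb V$ its basic representation. The highest weight $\Lambda_0$ of $\mathbb V$ satisfies $(\Lambda_0,\Lambda_0)=0$ and $(\Lambda_0,\gamma)=\gamma_0$ for $\gamma\in\Z^I$. The Weyl group conjugates of $\Lambda_0$ are called extremal weights. Put
$$
\zeta=\lambda/|\Gamma|-\tfrac k2\epsilon_0=-\tfrac k2(\theta+\epsilon_0).
$$
Let $\mathfrak b\subset\widehat{\mathfrak g}$ be generated by the Cartan subalgebra and the root spaces of the real roots $\gamma$ with $\zeta\cdot\gamma\in\Z$. Let $\mathbb V^{\mathfrak b}$ be the $\mathfrak b$-submodule generated by the extremal weight spaces.

\begin{thm}[\cite{BL}]\label{count}
The number of finite dimensional irreducible $H$-modules is the dimension of the weight space $\mathbb V^{\mathfrak b}[\Lambda_0-N\delta]$.
\end{thm}

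Theorem 1.2 of \cite{BL} is stated for a quantized quiver variety. This algebra is the spherical subalgebra of $H$, and its parameter is $\zeta$ modulo $\Z^I$ (see \cite[\S1.4]{EGGO} and \cite{Lo}). As explained in \cite{BL}, the statement for $H$ follows by the derived equivalences of \cite{GL}.

\section{Proof of Theorem \ref{mainth}}\label{proof}

\subsection{Irreducibility of $F(S)$}

\begin{lem}\label{necklace}
Let $m>0$ and let $\rho\in\C^I$ satisfy $\rho\cdot\delta\neq0$. Modulo $[\cP,\cP]+\cP\omega\cP$, the space $\cP_m$ is spanned by the elements $\sum_i\rho_ie_ig$, where $g\in\bigoplus_ie_i\cP_me_i$ and $g\omega\in[\cP,\cP]$.
\end{lem}

\begin{proof}
We use (\ref{cbh}) and the Morita invariance of the quotient by commutators. They identify $\cP/[\cP,\cP]$ with the corresponding quotient of $\Gamma\sharp TL$. They also identify $\cP/([\cP,\cP]+\cP\omega\cP)$ with the corresponding quotient of $\Gamma\sharp\Sym L$.

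In the second quotient we have $(u-\gamma u)\phi\gamma=0$ for $u\in L$, $\phi\in\Sym L$ and $\gamma\in\Gamma$. For $\gamma\neq1$ the operator $1-\gamma$ is invertible on $L$, so $(\Sym^mL)\gamma$ maps to zero. Therefore the part of degree $m$ is spanned by the invariants $\phi\in(\Sym^mL)^\Gamma$.

View such a $\phi$ as a symmetric tensor, and put $g=e\phi$. The coefficient of $1$ in $e_i$ is $\delta_i/|\Gamma|$. So $\sum\rho_ie_ig$ has the same class as $(\rho\cdot\delta)\phi/|\Gamma|$ in the second quotient.

The block idempotent of $V_i$ is a sum of $\delta_i$ conjugates of $e_i$. So $g\omega$ has the same class as $\phi\,(xy-yx)$ in the first quotient. This class is zero. Indeed, $\phi$ is a combination of powers $u^m$ with $0\ne u\in L$. For each such $u$ we can write $xy-yx=[u,u']$, and $u^m[u,u']=[u,u^mu']$.
\end{proof}

\begin{prop}\label{simple}
Let $\chi$ be as in (\ref{chi}). If $S$ is a simple $\chi$-equivariant $D$-module, then $F(S)$ is irreducible or zero.
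\end{prop}

\begin{proof}
Since $G$ is connected, $S$ is simple over $D$. Hence $S\otimes U^{\otimes N}$ is simple over $D\otimes\End\,U^{\otimes N}$. Averaging over $G$, we see that $F(S)$ is simple or zero over $\cE=(D\otimes\End\,U^{\otimes N})^G$. Let $\cE'\subset\cE$ be the subalgebra of elements which act on $F(S)$ as some element of $A$. It suffices to prove that $\cE'=\cE$.

Let $\cE_m$ be the Bernstein filtration. For $p\in\cP$ put $t(p)=\W(\Tr\,p(\bar X))$. By the first fundamental theorem of invariant theory, $\mathrm{gr}\,\cE$ is generated by the idempotents, the permutations, the matrices $\bar X_a^{(\ell)}$ and the symbols of the $t(p)$. In particular $\cE_0\subset\cE'$. Suppose that $m>0$ and $\cE_{m-1}\subset\cE'$. To prove $\cE_m\subset\cE'$, it is enough to show that $t(\cP_m)\subset\cE'$.

Let $g\in\bigoplus e_i\cP_je_i$ with $j\leq m$, so that $g(\bar X)$ takes values in $\mathfrak g$. Choose bases $\xi_\alpha,\xi^\alpha$ of $\mathfrak g$ which are dual for the trace form. Put $\phi_\alpha=\Tr(\xi^\alpha g(\bar X))$ and $q_\alpha=\Tr(\xi_\alpha\omega(\bar X))$. By (\ref{moment}), the element
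\begin{equation}\label{kill}
\sum_\alpha\W(\phi_\alpha)\Bigl(-\W(q_\alpha)+\chi'(\xi_\alpha)+\sum_\ell\xi_\alpha^{(\ell)}\Bigr)\in\cE
\end{equation}
kills $F(S)$. Since $q_\alpha$ is quadratic, the Moyal formula gives
$$
\W(\phi_\alpha)\W(q_\alpha)=\W(\phi_\alpha q_\alpha)+\tfrac12[\W(\phi_\alpha),\W(q_\alpha)]+(\text{terms of degree}\leq j-2).
$$
By equivariance of $g(\bar X)$, the sum of the commutators is $\pm\W(\Tr\,g(\bar X)\sum_\alpha[\xi_\alpha,\xi^\alpha])=0$. So (\ref{kill}) is congruent modulo $\cE_{j-1}$ to
$$
-t(g\omega)+\sum_i\chi'_i\,t(e_ig)+\sum_\ell g(X)^{(\ell)}.
$$
The last sum lies in $\cE'$. We conclude that
\begin{equation}\label{rel}
t(g\omega)-\sum_i\chi'_i\,t(e_ig)\in\cE'.
\end{equation}

The map $t$ vanishes on $[\cP,\cP]$. Taking $j=m-2$ in (\ref{rel}), we see that $t$ sends the degree $m$ part of $\cP\omega\cP$ into $\cE'$. Taking $j=m$ and $g\omega\in[\cP,\cP]$, we see that $t(\sum\chi'_ie_ig)\in\cE'$. Now $\chi'\cdot\delta=-\theta\cdot\delta\neq0$, so Lemma \ref{necklace} gives $t(\cP_m)\subset\cE'$.
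\end{proof}

\subsection{The $D$-modules $S_b$}

In this subsection $\chi$ is any element of $-\theta+\Z^I$. We adapt Lusztig's arguments for untwisted sheaves \cite[Chapters 12--14]{Lu}. The appearance of $\Psi$ is analogous to the endoscopy of \cite{LY}. The use of an anisotropic form to identify a subalgebra of a Hall algebra goes back to \cite{SVB}.

\begin{lem}\label{stalk}
Suppose that an object of $\cD^{\pm\chi}(\cM_\be)$, or a holonomic $\chi$-equivariant module, has a nonzero stalk or costalk at $x$. Then the dimension vector $\gamma$ of each indecomposable summand of $x$ satisfies $\theta\cdot\gamma\in\Z$.
\end{lem}

\begin{proof}
The group $\C^*$ which scales that summand fixes $x$. It acts rationally on the cohomology of the stalk or costalk, and its Lie algebra acts there with weight $\pm\chi\cdot\gamma$.
\end{proof}

Let $\beta\in\Sigma$. By Lemmas \ref{stalk} and \ref{roots}(ii), all objects of $\cD^\chi(\cM_{m\beta})$ have zero stalks and costalks outside the orbit of $x_\beta^{\oplus m}$. The stabilizer of this point is an extension of $GL(m)$ by a unipotent group. On its Lie algebra, $\chi$ is the differential of the character $\det^{\chi\cdot\beta}$. So $\cD^\chi(\cM_{m\beta})$ is equivalent to the untwisted category on the classifying stack of the stabilizer. It therefore has a unique simple object $\Delta_{m\beta}$, and
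\begin{equation}\label{ext}
\Hom^*(\Delta_{m\beta},\Delta_{m\beta})=H^*(BGL(m)).
\end{equation}
For a word $\bi=(\beta^1,\dots,\beta^r)$ put $\Delta_\bi=\Delta_{\beta^1}*\dots*\Delta_{\beta^r}$.

\begin{lem}\label{mackey}
For words $\bi,\bj$ of the same degree,
$$
\sum_n\dim\Hom(\Delta_\bi,\Delta_\bj[n])\,(-v)^{-n}=\varepsilon(\bi)\varepsilon(\bj)\{f_\bi,f_\bj\}.
$$
\end{lem}

\begin{proof}
Write $\Delta_\bi=\pi_!K_\bi$, where $K_\bi=p^*(\boxtimes_t\Delta_{\beta^t})[n_\bi]$ and $n_\bi=\dim p$. Let $\mathcal Z$ be the stack of representations with two flags of subrepresentations, of types $\bi$ and $\bj$. By base change, the $n$-th Hom space is dual to $H_c^{-n}(\mathcal Z,K_\bi\boxtimes\mathbb DK_\bj)$.

We stratify $\mathcal Z$ by the relative position of the flags. A stratum is given by a decomposition $U=\bigoplus U^{st}$ which splits both flags. The matrix of dimension vectors $\gamma^{st}=\dim U^{st}$ has the letters of $\bi$ as its row sums, and the letters of $\bj$ as its column sums. The stratum is the quotient of a vector space $E^0\oplus E^1\oplus E^2\oplus E^3$ by the stabilizer of the two flags. The four summands consist of the blocks $U^{st}\to U^{s't'}$ with, respectively,
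$$
s'=s,\ t'=t;\qquad s'=s,\ t'<t;\qquad s'<s,\ t'=t;\qquad s'<s,\ t'<t.
$$

On this space $K_\bi$ is pulled back from $E^0\oplus E^1$, and $\mathbb DK_\bj$ is pulled back from $E^0\oplus E^2$. Let $K'$ and $K''$ be the $!$-direct images on $E^0=\prod E_{\gamma^{st}}$ of these two complexes on $E^0\oplus E^1$ and $E^0\oplus E^2$. By the K\"unneth formula, the direct image of $K_\bi\boxtimes\mathbb DK_\bj$ on $E^0$ is a shift of $K'\otimes K''$.

The complexes $K'$ and $K''$ are equivariant under $\prod G_{\gamma^{st}}$, with twists $\chi$ and $-\chi$. Suppose that $K'\neq0$. By Lemma \ref{stalk}, each $\gamma^{st}$ is then a sum of positive roots on which $\theta$ is integral. By Lemma \ref{roots}(ii), each row of the matrix has only one nonzero entry. If $K''\neq0$, the same holds for the columns.

So the only strata that contribute are those given by the permutations $w$ in (\ref{form}). Such a stratum is a vector bundle stack over $\prod_t\cM_{\beta^t}$, of relative dimension
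$$
n_w=-\sum_{s<t,\ w(s)<w(t)}\langle\beta^t,\beta^s\rangle .
$$
Our complex on it is the pullback of $\boxtimes_t(\Delta_{\beta^t}\otimes\mathbb D\Delta_{\beta^t})[n_\bi+n_\bj]$. We have $n_\bi+n_\bj-2n_w=-\iota(w)$. By (\ref{ext}), the stratum contributes $(-v)^{\iota(w)}(1-v^{-2})^{-r}$.

Finally, $(-1)^{\iota(w)}=\varepsilon(\bi)\varepsilon(\bj)$ does not depend on $w$. So all contributions lie in degrees of one parity, and the long exact sequences of the stratification split.
\end{proof}

Let $\cK_\bd$ be the free $\cA$-module on the simple objects that occur, up to shift, in the complexes $\Delta_\bi$ of degree $\bd$. We give semisimple complexes classes in $\cK_\bd$ by the rule $[K[1]]=-v[K]$. The module $\cK_\bd$ has a bar involution which fixes the simple objects. It also has the $\cA$-bilinear form
$$
\{S,S'\}=\sum_n\dim\Hom(S,S'[n])(-v)^{-n}\ \in\ \delta_{S,S'}+v^{-1}\Z[[v^{-1}]].
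$$

\begin{prop}\label{basis}
The rule $\psi(f_\bi)=\varepsilon(\bi)[\Delta_\bi]$ defines an $\cA$-linear map from the degree $\bd$ part of $\ff_\cA$ to $\cK_\bd$. For each $b\in\B_\bd$ there is a simple object $S_b$ with $\psi(b)=\pm[S_b]$.
\end{prop}

\begin{proof}
By Section \ref{twisted}, $[\Delta_\bi]$ is bar invariant. So the left side in Lemma \ref{mackey} equals $\{[\Delta_\bi],[\Delta_\bj]\}$. Thus $\psi$ is an isometry from the degree $\bd$ part of the free algebra to $\cK_\bd\otimes\Q(v)$, and it commutes with the bar involutions.

Let $\kappa=\sum\kappa_S[S]$ be a nonzero element of $\cK_\bd\otimes\Q(v)$, and expand its coefficients in $\Q((v^{-1}))$. Let $v^j$ be the highest power which occurs, with coefficients $c_S$. Then
\begin{equation}\label{lead}
\{\kappa,\kappa\}=\Bigl(\sum c_S^2\Bigr)v^{2j}+\text{lower terms}.
\end{equation}
In particular $\{\kappa,\kappa\}\ne0$. Hence $\psi$ kills the radical and descends to $\ff$.

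The complex $\Delta_\beta^{*m}$ is a sum of shifts of $\Delta_{m\beta}$, so its class is $c(v)[\Delta_{m\beta}]$ for some $c(v)\in\cA$. Comparing norms by means of (\ref{ext}), we get $c(v)^2=([m]!)^2$, so $c(v)=\pm[m]!$. By associativity,
$$
\psi\bigl(f_{\beta^1}^{(m_1)}\cdots f_{\beta^r}^{(m_r)}\bigr)=\pm[\Delta_{m_1\beta^1}*\dots*\Delta_{m_r\beta^r}]\in\cK_\bd .
$$
This proves the first claim.

Now take $\kappa=\psi(b)$. Its coefficients are bar invariant elements of $\cA$, and its norm lies in $1+v^{-1}\Z[[v^{-1}]]$. By (\ref{lead}) we have $j=0$ and $\sum c_S^2=1$. Bar invariance forces the coefficients to be constant, so $\kappa=\pm[S]$ for a single $S$.
\end{proof}

\subsection{The character of $F(S_b)$}

\begin{lem}\label{cusp}
Let $\beta\in\Sigma$. As a $G_\beta$-module, the $D$-module $\Delta_\beta$ is induced from the character $z\mapsto z^{\chi\cdot\beta}$ of the subgroup $\C^*$ of scalars.
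\end{lem}

\begin{proof}
Reversing an arrow $a$ changes $\langle\delta,\beta\rangle$ by $\pm(\delta_{t(a)}\beta_{h(a)}-\delta_{h(a)}\beta_{t(a)})$. Since $\beta$ is not proportional to $\delta$, there is an orientation with $\langle\delta,\beta\rangle\neq0$. It has no oriented cycle, because $\langle\delta,\cdot\rangle=0$ for a cyclic orientation.

Let $E'$ be the representation space for this orientation. The Fourier transform identifies the algebras of differential operators on $E_\beta$ and $E'$. The identification is $G_\beta$-equivariant, and it changes the vector fields of the action by an integral character which vanishes on scalars. So $\Delta_\beta$, with the same $G_\beta$-action, becomes a simple holonomic $\tilde\chi$-equivariant module on $E'$, where $\tilde\chi\in\chi+\Z^I$ and $\tilde\chi\cdot\beta=\chi\cdot\beta$.

In the new orientation $\End\,x_\beta=\C$. The orbit of $x_\beta$ is therefore $G_\beta/\C^*$, and it is open because $\dim E'=\dim G_\beta-1$. By Lemmas \ref{stalk} and \ref{roots}(ii), our module has zero costalks outside this orbit. So it is the direct image of its restriction to the orbit. This restriction is simple, so it is the homogeneous line bundle on $G_\beta/\C^*$ of weight $\chi\cdot\beta$.
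\end{proof}

From now on $\chi$ is given by (\ref{chi}). Let $\bi$ be a word of degree $\bd$. Write $U=\bigoplus U^t$ with $\dim U^t=\beta^t$, and let $z\in G$ act on $U^t$ by the scalar $z_t$.

\begin{prop}\label{euler}
Let $Z$ be a finite dimensional rational $G$-module. The spaces $(H^n\Delta_\bi\otimes Z)^G$, where $H^n\Delta_\bi$ are the cohomology $D$-modules, are finite dimensional, and
$$
\sum_n(-1)^n\dim(H^n\Delta_\bi\otimes Z)^G=\CT\bigl[\Phi_\bi(z)\,\Tr(z|Z)\bigr].
$$
\end{prop}

\begin{proof}
Let $P$ be the stabilizer of the flag $U^1\subset U^1\oplus U^2\subset\cdots$. Let $G'=\prod G_{\beta^t}$ be its Levi subgroup and $\fn$ its nilradical. Write $E=E^+\oplus\bigl(\bigoplus_tE_{\beta^t}\bigr)\oplus E^-$, where the first two summands form the subspace of representations which preserve the flag.

On $E$, the complex $\Delta_\bi$ is the direct image of a $\chi$-equivariant $D$-module on $G/P\times E$. The restriction of this module to the base point of $G/P$ is the external product of $\C[E^+]$, the $\Delta_{\beta^t}$, and the delta module on $E^-$. As a $G'$-module it is
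$$
J=\Sym\,(E^+)^*\otimes\bigotimes_t\Delta_{\beta^t}\otimes\Sym\,E^-\otimes\det E^- .
$$

We compute the direct image by the relative de Rham complex, shifted by $\dim\fn$. The fibre of $\Omega^j_{G/P}$ is $\wedge^j\fn$. The $G$-invariants in the cohomology of a homogeneous bundle on $G/P$ are computed by the $G'$-invariant $\fn$-cochains of its fibre. So the spaces in the proposition are obtained, by taking cohomology finitely many times, from the spaces
$$
\bigl(\wedge^l\fn^*\otimes\wedge^j\fn\otimes J\otimes Z\bigr)^{G'}\qquad\text{in degree }j+l-\dim\fn .
$$
By Lemma \ref{cusp} and Frobenius reciprocity, such a space is the space of $z$-invariants in the same tensor product, with each $\Delta_{\beta^t}$ replaced by the character $z_t^{\chi\cdot\beta^t}$.

Fix $s<t$, and put $u=z_t/z_s$ and $h=\beta^s\cdot\beta^t$. The corresponding blocks of $\fn^*$, $(E^+)^*$ and $E^-$ all have weight $u$. Their dimensions are $h$, $h-\langle\beta^t,\beta^s\rangle$ and $h-\langle\beta^s,\beta^t\rangle$. The weights $z_t/z_s$ with $s<t$ lie in an open half space, so the spaces of invariants are finite dimensional. The pair $(s,t)$ contributes to the Euler characteristic the factor
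$$
\frac{(-1)^h(1-u)^h(1-u^{-1})^h\,u^{h-\langle\beta^s,\beta^t\rangle}}{(1-u)^{2h-(\beta^s,\beta^t)}}=u^{-\langle\beta^s,\beta^t\rangle}(1-u)^{(\beta^s,\beta^t)} .
$$
By (\ref{chi}), $\chi\cdot\beta^t=-\theta\cdot\beta^t-1-\sum_{s\neq t}\langle\beta^t,\beta^s\rangle$. Multiplying all these factors and the monomials $z_t^{\chi\cdot\beta^t}$, we obtain
$$
\prod_tz_t^{-\theta\cdot\beta^t-1-\sum_{s<t}(\beta^s,\beta^t)}\prod_{s<t}(1-z_t/z_s)^{(\beta^s,\beta^t)}=\Phi_\bi(z).\qedhere
$$
\end{proof}

Now let $n(\bd)=N$, and apply the proposition to the $\G_N$-multiplicity spaces of $Y_\bd^{\otimes N}$. We find that $F(S)$ is finite dimensional for each simple generator $S$ of $\cK_\bd$. Consider the additive map on $\cK_\bd$ which sets $v=1$ and sends $[S]$ to the character of $F(S)$. It sends $[\Delta_\bi]$ to $\varepsilon(\bi)\Theta_\bi$, and hence $\psi(f_\bi)$ to $\Theta_\bi$.

So $\Theta$ is well defined on $U^-_\bd$. By Proposition \ref{basis}, the module
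$$
M_b:=F(S_b)
$$
has character $\pm\Theta(b)$. It is irreducible or zero by Proposition \ref{simple}. This proves Theorem \ref{mainth}(i).

\subsection{Vertex operators and linear independence}

The link between characters of wreath products and vertex operators is due to Frenkel, Jing and Wang \cite{FJW}. Let $\cF$ be the polynomial ring in variables $p_m^{(i)}$ of degree $m$, for $m\geq1$ and $i\in I$. Put $p_m(\beta)=\sum\beta_ip_m^{(i)}$. The characteristic map \cite[Chapter I, Appendix B]{Ma} identifies $\cF_N$ with the class functions on $\G_N$. It sends $g\mapsto\Tr(gz|Y_\bi^{\otimes N})$ to the degree $N$ part of $\prod_t\exp\sum_mp_m(\beta^t)z_t^m/m$.

Let $\partial_m(\beta)$ be the derivation of $\cF$ with $\partial_m(\beta)p_{m'}(\gamma)=m\delta_{m,m'}(\beta,\gamma)$. Define
$$
\sum_{j\in\Z}T_{\beta,j}\,z^j=T_\beta(z)=\exp\Bigl(\sum_mp_m(\beta)\frac{z^m}m\Bigr)\exp\Bigl(-\sum_m\partial_m(\beta)\frac{z^{-m}}m\Bigr).
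$$
On the space $\bigoplus_{\be\in\Z\Sigma}\cF\,|\be\rangle$ we define operators $h_\beta,e_\beta,f_\beta$ for $\beta\in\Sigma$. With $j=\mu_\be(h_\beta)$ and $\phi\in\cF$, we let $h_\beta$ act on $\cF|\be\rangle$ by $j$, and put
\begin{align*}
e_\beta\,\phi|\be\rangle&=(-1)^{\langle\be,\beta\rangle}\,(T_{-\beta,-j-1}\phi)\,|\be+\beta\rangle,\\
f_\beta\,\phi|\be\rangle&=(-1)^{\langle\be-\beta,\beta\rangle}\,(T_{\beta,j-1}\phi)\,|\be-\beta\rangle .
\end{align*}

Up to sign, $e_\beta$ and $f_\beta$ are the zero modes of the lattice vertex operators of $-\beta$ and $\beta$. For vectors of norm $2$ with pairwise nonpositive products, these zero modes satisfy the Chevalley--Serre relations \cite{FK,Bo}. So we have an action of $\fa$.

The operators $e_\beta$ and $f_\beta$ change the degree in $\cF$ by $-j-1$ and $j-1$, and they change $j$ by $2$ and $-2$. Hence they are locally nilpotent, and the module is integrable. If $\mu_\bd$ is dominant, then all the $e_\beta$ kill $|\bd\rangle$, so this vector generates a copy of $\sL(\mu_\bd)$.

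The usual normal ordering gives
$$
T_{\beta^1}(z_1)\cdots T_{\beta^r}(z_r)\,1=\prod_{s<t}(1-z_t/z_s)^{(\beta^s,\beta^t)}\prod_t\exp\sum_mp_m(\beta^t)\frac{z_t^m}m .
$$
Let $\bi$ have degree $\bd$, with $n(\bd)=N$. In $f_\bi|\bd\rangle$ the $t$-th operator is applied at $\be=\beta^1+\dots+\beta^t$. It extracts the coefficient of $z_t$ to the power $\theta\cdot\beta^t+1+\sum_{s<t}(\beta^s,\beta^t)$. These exponents add up to $N$, and the signs multiply to $\varepsilon(\bi)$. Comparing with (\ref{char}), we get $f_\bi|\bd\rangle=\Theta_\bi|0\rangle$. Therefore
\begin{equation}\label{vertex}
b\,|\bd\rangle=\Theta(b)\,|0\rangle\qquad\text{for }b\in\B_\bd .
\end{equation}

Suppose that $n(\bd)=n(\bd')=N$ and $\mu_\bd=\mu_{\bd'}$. Then $\bd-\bd'$ is orthogonal to $\Sigma$, hence to itself, so $\bd-\bd'=j\delta$. Now $0=n(\bd)-n(\bd')=j\,\theta\cdot\delta$, so $\bd=\bd'$.

Thus, as $\bd$ runs over the degrees occurring in $\B(N)$, the vectors $|\bd\rangle$ generate pairwise non-isomorphic irreducible $\fa$-modules. The sum of these modules is direct. By Section \ref{canon}, the vectors (\ref{vertex}) with $b\in\B(N)$ are linearly independent. This proves Theorem \ref{mainth}(ii).

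\subsection{Completeness}

The modules $M_b$, $b\in\B(N)$, are irreducible and pairwise non-isomorphic. By Theorem \ref{count}, it remains to prove that
\begin{equation}\label{bound}
\dim\mathbb V^{\mathfrak b}[\Lambda_0-N\delta]\leq|\B(N)|.
\end{equation}
The root systems of $\fa$ and $\mathfrak b$ are different, and we compare them through the linear map
$$
\tau:\C^I\to\C^I,\qquad\tau\beta=-\beta+(\beta_0+\theta\cdot\beta)\,\delta .
$$
It preserves the form $(\ ,\ )$. Using $\theta\cdot\delta=-2/k$, we find
$$
\tau\delta=(\theta\cdot\delta)\,\delta,\qquad(\tau\beta)_0=\theta\cdot\beta,\qquad\zeta\cdot\tau\beta=\beta_0+\theta\cdot\beta .
$$
So $\tau$ is invertible, with $\tau^{-1}\gamma=-\gamma+(\zeta\cdot\gamma)\delta$. It maps $\Psi$ bijectively onto the set of real roots $\gamma$ with $\zeta\cdot\gamma\in\Z$.

For distinct $\beta,\beta'\in\Sigma$ the vector $\tau\beta-\tau\beta'$ has norm at least $4$, so it is not a root. Hence root vectors for the roots $\pm\tau\beta$, $\beta\in\Sigma$, define a homomorphism $\fa\to\mathfrak b$. By Lemma \ref{roots}(iii), its image and the Cartan subalgebra generate $\mathfrak b$.

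Let $\eta$ be an extremal weight, so that $(\eta,\eta)=0$ and $(\eta,\delta)=1$. We claim that $(\eta,\tau\beta)<0$ for only finitely many $\beta\in\Psi^+$. This is clear if $\Psi$ is finite. Otherwise $k$ is rational, so $(\eta,\tau\delta)=-2/k>0$ by our assumption on $k$, and the claim follows because there are finitely many real roots modulo $\delta$.

If $(\eta,\tau\beta)<0$ for some $\beta\in\Sigma$, we reflect $\eta$ in $\tau\beta$. By Lemma \ref{roots}(iii) this lowers the finite number just considered, and it does not change the $\mathfrak b$-module generated by $\mathbb V[\eta]$. So $\mathbb V^{\mathfrak b}$ is generated by the lines $\mathbb V[\eta]$ with $\eta$ extremal and $(\eta,\tau\beta)\geq0$ for all $\beta\in\Sigma$.

For such an $\eta$ the vectors $\eta+\tau\beta$ have positive norm, so they are not weights of $\mathbb V$. Hence $\mathbb V[\eta]$ generates the integrable highest weight $\fa$-module $U^-\mathbb V[\eta]$. Its part of weight $\Lambda_0-N\delta$ is $U^-_\bd\,\mathbb V[\eta]$, where $\bd$ is determined by
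$$
\eta=\Lambda_0-N\delta+\tau\bd .
$$
This part is zero unless $\bd$ is a sum of elements of $\Sigma$. In that case the equation $(\eta,\eta)=0$ says that $n(\bd)=N$, and the highest weight is
$$
(\eta,\tau\beta)=\theta\cdot\beta+(\bd,\beta)=\mu_\bd(h_\beta).
$$
So the dimension of this part is $|\B(N)\cap\B_\bd|$. Different $\eta$ give different $\bd$, and summing over $\eta$ gives (\ref{bound}). Theorem \ref{mainth} is proved.

\begin{proof}[Proof of Corollary \ref{rect}]
The element $b=\prod_jf_{\beta^j}^{(l_j)}$ is a product of commuting divided powers, so it lies in $\B$. Its degree $\bd$ has $n(\bd)=\sum l_jm_j=N$. The series $\Phi_\bi$ of the corresponding word is, up to sign, a product over $j$ of the expressions
$$
\prod_tz_t^{-m_j}\prod_{s\neq t}(1-z_s/z_t),
$$
each in its own $l_j$ variables. By the Weyl integration formula, $\pm\Theta(b)$ is the character of the multiplicity space of $\prod_j\det^{m_j}$ in the $\prod_jGL(l_j)$-module $\bigl(\bigoplus_jY_{\beta^j}\otimes\C^{l_j}\bigr)^{\otimes N}$. By Schur--Weyl duality this space is $M$. So $M_b$ is an irreducible extension of $M$, by Theorem \ref{mainth}(i). By (ii) and (iii), any other extension has the same composition factors, and is therefore isomorphic to $M_b$.
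\end{proof}

\end{document}
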